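# GREAT SPHERE FIBRATIONS and the HOMOTOPY TYPES of their MAPPING CONES

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Gluck, Warner and Yang conjectured in 1983 that every smooth fibration of a round sphere by great subspheres is topologically equivalent to a Hopf fibration. We show that this is false for great 3-sphere fibrations of $S^{4n+3}$ for all sufficiently large $n$, and that for infinitely many $n$ it is false even up to homotopy.*

**THEOREM A.** ***Let $p\ge 11$ be prime and let $4n+4=2p(p^2+3)$. Then $S^{4n+3}$ has $(p-1)/2$ smooth fibrations by great 3-spheres whose mapping cones are homotopy equivalent neither to $HP^{n+1}$ nor to one another. In particular, none of them is fibre homotopy equivalent to a Hopf fibration.***

**THEOREM B.** ***For every sufficiently large $n$, the sphere $S^{4n+3}$ has a smooth fibration by great 3-spheres which is not topologically equivalent to a Hopf fibration.***

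# INTRODUCTION

## The conjecture.

Two fibrations of a sphere are ***topologically equivalent*** if some homeomorphism carries the fibres of one to those of the other. The ***mapping cone*** of a great sphere fibration is the closed manifold obtained from the ball by collapsing each fibre on its boundary to a point. For the Hopf fibration of $S^{4n+3}$ by 3-spheres, it is $HP^{n+1}$.

Every Blaschke manifold is homeomorphic to such a mapping cone. This led to the conjecture in [Gluck-Warner-Yang 1983], which is restated in [Cahn-Gluck-Nuchi 2018] and heads the list of questions in [Harrison 2022].

The conjecture holds for circles in $S^3$ [Gluck-Warner 1983], and for 3-spheres in $S^7$ and 7-spheres in $S^{15}$ [Gluck-Warner-Yang 1983]. Proofs for circles in all dimensions were offered in [Yang 1990] and [McKay 2004], but both have gaps, recorded in [McKay 2015].

[Gluck-Yang 2019] showed that one feature of the 3-sphere is lost in higher dimensions: the hyperplanes orthogonal to a great circle fibration need not form a contact structure. That failure is visible near a single fibre. The failure found here is global, and it shows that having great spheres as fibres does not determine even the homotopy type of the mapping cone.

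## Key propositions, informally phrased.

A compact group $G$ of isometries of $S^{4n+3}$ may contain many copies of $S^3$, each of which gives a Hopf fibration. On each orbit of $G$ we are free to choose which copy to use.

**PROPOSITION 1.** ***A $G$-invariant map $f:S^{4n+3}\to S^j$ and an element $c\in\pi_{j-1}(S^3)$ give a smooth great 3-sphere fibration $F(c,f)$.***

**PROPOSITION 2.** ***If $p$ divides $n+1$, the homotopy type of its mapping cone remembers the stable product of $c$ and $f$, modulo $p$ and up to sign.***

**PROPOSITION 3.** ***In other dimensions, a similar product can still show that $F(c,f)$ is not topologically a Hopf fibration.***

**PROPOSITION 4.** ***At large primes, a map which is invariant under a maximal torus can be averaged to one which is invariant under $G$.***

## Tools.

Throughout, $p\ge 11$ is prime, and

$$q=2p-2,\qquad \ell=pq-2,\qquad N=4n+4 .$$

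Stable homotopy classes are localized at $p$, as are all groups in Tools 1–3. We write $\pi_i^s$ for the stable stems and $\mathcal P$ for the first Steenrod power, which has degree $q$.

**TOOL 1.** ***For $0<i<\ell$, the group $\pi_i^s$ vanishes unless $i\equiv-1 \pmod q$. The groups $\pi^s_{q-1}$ and $\pi^s_\ell$ have order $p$, with generators $\alpha_1$ and $\beta_1$, and $\mathcal P$ detects $\alpha_1$. For $1\le s<p$, Toda's element $\beta_s$ has order $p$ and lies in stem $s\ell+2p(s-1)$. For $0\le r\le p-3$, the product $\alpha_1\beta_1^r\beta_s$ is nonzero modulo $p$.***

See [Oka 1971, 1972] and [Ravenel 1986, Chapter 4]. Here is a direct check of the last assertion, in Ravenel's notation.

The product has Adams–Novikov filtration $2r+3<q$. By sparseness, no differential reaches this filtration and no lower one occurs in the same stem. So it is enough to show that its class in $E_2$ is nonzero modulo $p$.

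Put $A=F_p[v_2]/(v_2^p)$. Killing all generators other than $v_2$ and $t_1$ maps the Hopf algebroid $BP_*BP$ to $A[t_1]/(t_1^p)$. Compatibility with the right unit on $v_1,v_2$ and the coproduct on $t_1,t_2,t_3$ follows from the standard formulas, and on the later generators it holds for reasons of degree. The target has cohomology $A\otimes\Lambda(h_0)\otimes F_p[b_0]$, and $\alpha_1$ goes to $\pm h_0$.

Now $\beta_s=\delta_0\delta_1(v_2^s)$, and $\eta_Rv_2\equiv v_2+v_1t_1^p-v_1^pt_1 \pmod p$. The only term of $\delta_1(v_2^s)$ which contributes to the image of $\beta_s$ is $sv_2^{s-1}t_1^p$, and it contributes $\pm sv_2^{s-1}b_0$. Hence our product goes to $\pm sv_2^{s-1}h_0b_0^{r+1}\neq0$.

**TOOL 2.** ***(a) Stabilization from $S^{2k-1}$ is bijective in stems below $kq-2$, and onto in stem $kq-2$. The first torsion in $\pi_*(S^3)$ is generated by a class $\alpha\in\pi_{2p}(S^3)$ of order $p$, which stabilizes to $\alpha_1$.***

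***(b) The James–Hopf invariant $H:\pi_i(S^3)\to\pi_i(S^{2p+1})$ satisfies $H(c\circ\Sigma e)=H(c)\circ\Sigma e$. Its image contains $\Sigma^2z$ whenever $z\in\pi_{i-2}(S^{2p-1})$ and $pz=0$.***

See [Toda 1962, Chapter XIII]. In Toda's exact sequence, the map which follows $H$ takes $\Sigma^2z$ to $pz$.

**TOOL 3.** ***If $e\in\pi_i(S^{2p})$ is a double suspension and $\alpha\circ e=0$, then the stable class of $e$ is divisible by $p$.***

By [Snaith 1974] and [Cohen-Lada-May 1976], the Moore spectrum $S^q\cup_pe^{q+1}$ is a stable summand of $\Omega^2S^3$. The double adjoint of $\alpha$ projects to a generator of its bottom homotopy group. So $e$ dies in this Moore spectrum, and is therefore a multiple of $p$.

**TOOL 4.** ***If a compact Lie group acts smoothly on a compact $F_p$-acyclic manifold, then the orbit space is $F_p$-acyclic.***

This is a case of the Conner conjecture, proved in [Oliver 1976].

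**TOOL 5.** ***Fix a smooth function $\psi$ on $R^2/Z^2$. For $0\le\nu\le P^4$ and any interval $I\subset[P,2P]$,***

$$\sum_{p\in I\text{ prime}}\psi(\nu/p,\nu/p^2)=\int_I\psi(\nu/t,\nu/t^2)\,\frac{dt}{\log t}+O\Big(\frac{P}{\log^2P}\Big).$$

This is a case of the equidistribution estimate in Section 1 of [Matomäki et al. 2022]. We use it only to choose the prime in Theorem B.

## Remarks.

- Blaschke manifolds modelled on $HP^n$ are homotopy equivalent to it according to [Sato 1986], and a proof of the full Blaschke conjecture is announced in [OpenAI 2026]. By Theorem A, no such result can follow just from the fact that the cut locus map at one point is a great sphere fibration.

- Our base spaces are all homotopy equivalent to $HP^n$. The conjecture for great *circles* is not settled here, and the dimensions above are not claimed to be the smallest possible.

- The detection of $\beta_1$ by the relation $\mathcal P^p=0$, used in Lemma 2, goes back to Toda. Representing stable classes by manifolds with a Lie group action is the theme of [Knapp 1978]. Obstructions to extending maps $HP^n\to HP^\infty$, the subject of Lemma 1, were studied by K-theory in [Feder-Gitler 1973].

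# GREAT 3-SPHERE FIBRATIONS

## The groups.

We use one of the two representations

$$G=U(4)\ \text{ on }\ V=C^4\otimes C^m,\qquad G=U(4)\times U(6)\ \text{ on }\ V=(C^4\otimes C^m)\oplus(C^6\otimes C^{m'}).$$

The unit sphere is $S(V)=S^{N-1}$. Viewed as a space of matrices, $V$ is the sum of its four or ten ***rows***. The diagonal torus $T\subset G$ rotates the rows independently. The Weyl group $W$ permutes them, and its order is prime to $p$.

Write $C^4=C^2\otimes C^2$ and $C^6=C^2\otimes C^3$. Let $K\subset G$ be the copy of $SU(2)=S^3$ which acts on the first factors. Its orbits form a Hopf fibration $h:S(V)\to HP^n$. The circle $K\cap T$ acts on each row by $z$ or by $\bar z$, and has orbit space $CP^{2n+1}$.

Let $\mathcal K=G/N_G(K)$ be the manifold of subgroups conjugate to $K$. Their Lie algebras form a 3-plane bundle $\mathfrak k$ over $\mathcal K$.

## The two halves of a fibration.

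Let $\pi:S(V)\to M$ be a smooth great 3-sphere fibration. The 4-planes spanned by the fibres form a vector bundle $E$ over $M$. By the Gysin sequence, $H^*(M)=Z[e]/(e^{n+1})$, where $e$ is the Euler class of $E$.

Since $M$ is 3-connected, the structure group of $E$ lifts to $Spin(4)=S^3\times S^3$. This gives two maps

$$\mu_+,\ \mu_-:M\to BS^3=HP^\infty .$$

The associated 3-plane bundles are the two ideals $\Lambda^\pm$ of $\mathfrak{so}(E)$, and they determine $\mu_\pm$ up to homotopy. If $u$ generates $H^4(HP^\infty)$, then $e=\pm(\mu_+^*u-\mu_-^*u)$. The bundle $\pi^*E$ has a unit section, so $\mu_+\pi\simeq\mu_-\pi$.

For $c\in\pi_{j-1}(S^3)$, we write $\hat c$ for the corresponding element of $\pi_j(HP^\infty)$.

**PROPOSITION 1. Let $f:S(V)\to S^j$ be smooth and $G$-invariant, with $j>4$, and let $c\in\pi_{j-1}(S^3)$ have odd order. Then there is a smooth great 3-sphere fibration $F(c,f)$ of $S(V)$ with the following properties.**

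**(a) The map $f$ descends to the base $M$, and $\mu_+\simeq\hat c\circ f$.**

**(b) The map $\mu_-$ deforms to a homotopy equivalence $M\to HP^n$.**

**(c) Off any one level set of $f$, there is a diffeomorphism from the Hopf fibration to $F(c,f)$ which preserves $f$ and is an isometry on each fibre.**

**Proof.**

We first find a smooth map $\varphi:S^j\to\mathcal K$ such that $\varphi^*\mathfrak k$ has clutching function $\mathrm{Ad}\circ c$.

In a factor $U(2k)$ of $G$, the subgroup $1\otimes U(k)$ commutes with $K$. Since $c$ has odd order, we can form $c'=-\tfrac k2c$, and we place it in $SU(2)\subset U(k)$. Then $c\otimes c'$ represents $kc+2c'=0$ in $\pi_{j-1}(U(2k))$. Doing this in each factor gives a class in $\pi_{j-1}(N_G(K))$ which dies in $G$. It is therefore the boundary of a class $\varphi\in\pi_j(\mathcal K)$. It acts on the Lie algebra of $K$ by $\mathrm{Ad}\circ c$, as required.

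Now let $K_x$ be the subgroup $\varphi(f(x))$, and declare the fibre through $x$ to be the great 3-sphere $K_x\cdot x$. If $y$ lies on it, then $f(y)=f(x)$ and so $K_y=K_x$. Hence these spheres partition $S(V)$.

Remove any point from $S^j$. On what remains we can write $\varphi=gKg^{-1}$, with $g$ a smooth map to $G$. Over this set, the map

$$x\mapsto g(f(x))\,x$$

is a diffeomorphism, with inverse $x\mapsto g(f(x))^{-1}x$. It carries Hopf fibres isometrically to the new ones. Thus the partition is smoothly locally trivial. Its quotient injects continuously into the Grassmann manifold, and so is Hausdorff. This gives the fibration and proves (c).

The Lie algebra of $K$ acts on each Hopf 4-plane as the imaginary quaternions, filling out one ideal of $\mathfrak{so}(4)$. The same is true for each conjugate of $K$. With the appropriate orientation of $E$, we get $\Lambda^+=f^*\varphi^*\mathfrak k$, which proves (a).

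Since $j>4$, we have $\mu_+^*u=0$, and so $\mu_-^*u=\pm e$. Compressed into $HP^n$, the map $\mu_-$ is a cohomology isomorphism between simply connected manifolds. This proves (b). ∎

# INVARIANTS

## Maps of quaternionic projective space.

**LEMMA 1. Suppose that $p$ divides $n+1$, and that $g:HP^n\to HP^\infty$ is an isomorphism on $H^4$. Write $g\circ h=\hat w$, with $w\in\pi_{N-2}(S^3)$. Then the stable class of $w$ is divisible by $p$.**

**Proof.**

We localize at $p$. Let $k=(p-1)/2$, and let $B=HP^k$, which has dimension $q$. Write $B=B'\cup_\phi e^q$, with $B'=HP^{k-1}$.

Consider $X=(S^{4k+3}\times S^{N-1})/S^3$. Its projections to $B$ and to $HP^n$ are isomorphisms on $H^4$. The first makes $X$ the sphere bundle of $n+1$ copies of the Hopf 4-plane bundle over $B$. The second restricts to $h$ on each fibre of the first.

By Tool 1, the group of stable spherical fibrations over $B$ is a quotient of $H^q(B;\pi^s_{q-1})=Z/p$. As $p$ divides $n+1$ and $N-1>q+1$, the bundle $X\to B$ is fibre homotopy trivial. Following the second projection by $g$, we obtain a map

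$$\Phi:B\times S^{N-1}\to HP^\infty .$$

It is an isomorphism on $H^4$, and its restriction to $S^{N-1}$ is $\hat w$.

Let $\mathcal A\to B$ be the fibration of pointed spaces whose fibre over $b$ is the space of loops in $HP^\infty$ based at $\Phi(b,*)$. This fibre is $S^3$ up to homotopy. Adjoint to $\Phi$ is a fibrewise pointed map

$$B\times S^{N-2}\to\mathcal A$$

which is $w$ on one fibre.

The fibration $\mathcal A$ is pulled back from the adjoint bundle over $HP^\infty$. That is the fibrewise compactification of a 3-plane bundle whose pullback to $CP^\infty$ is $L^{\otimes2}\oplus R$. Its Thom class $U$ thus satisfies $\mathcal PU=(2c_1(L))^{p-1}U=\pm u^kU$. This remains nonzero over $B$, so $\mathcal A$ is nontrivial.

On the other hand, by Tool 2(a), the identity component of the space of pointed self-maps of $S^3$ is $(q-2)$-connected, and its $\pi_{q-1}$ is generated by $\alpha$. So $\mathcal A$ is trivial over $B'$, and it is glued over the top cell by a map

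$$S^{q-1}\times S^3\to S^3,\qquad (z,x)\mapsto\alpha'(z\wedge x)\cdot x,$$

where $\alpha'$ is a nonzero multiple of $\alpha$.

Over $B'$, our fibrewise map is a map $\sigma:B'\times S^{N-2}\to S^3$. Over the top cell it is homotopic to the constant family $w$. Comparing the two on the boundary of that cell gives

$$\sigma(\phi(z),y)\cdot w(y)^{-1}\ \simeq\ \alpha'(z\wedge w(y)).$$

Both sides define classes in $\pi_{q+N-3}(S^3)$. The left one factors through $\Sigma^{N-2}\phi$. This is null, because the cells of $B'$ involve only stems strictly between $0$ and $q-1$. Hence $\alpha\circ\Sigma^{q-1}w=0$, and Tool 3 finishes the proof. ∎

## An invariant of the mapping cone.

For the fibration $F(c,f)$, define $v\in\pi_{N-2}(S^3)$ by $\hat v=\hat c\circ f$, where $f$ is regarded as a map of spheres. The Hopf fibration is the case $c=0$ with $\varphi$ constant, and it has $v=0$.

**PROPOSITION 2. Suppose that $p$ divides $n+1$. If two fibrations of $S^{N-1}$ given by Proposition 1 have homotopy equivalent mapping cones, then their classes satisfy $v\equiv\pm v'$ in $\pi^s_{N-5}/p$.**

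**Proof.**

Let $\iota:S^4\to HP^n$ be the inclusion. Since the fibre of $h$ is contractible in $S^{N-1}$,

$$\pi_{N-1}(HP^n)=Z\,h\ \oplus\ \iota\circ\Sigma\pi_{N-2}(S^3).$$

Inclusion into $HP^\infty$ kills $h$ and takes $\iota\circ\Sigma w$ to $\hat w$.

By Proposition 1(b), the mapping cone of $F(c,f)$ is homotopy equivalent to $HP^n\cup_ae^N$, with $a=\mu_-\pi$. The same splitting for $\pi$ shows that $a$ generates an infinite cyclic summand. In $HP^\infty$ we have $\mu_-\pi\simeq\mu_+\pi=\hat v$. Therefore

$$a=\pm h+\iota\circ\Sigma v ,$$

and likewise $a'=\pm h+\iota\circ\Sigma v'$.

A cellular homotopy equivalence between the two mapping cones restricts to a homotopy equivalence $g$ of $HP^n$ with $g\circ a=\pm a'$. Since $g\circ\iota=\pm\iota$, passing to $HP^\infty$ gives $g\circ h=\pm\hat v\pm\hat v'$. Now apply Lemma 1. ∎

## An invariant of the bundle.

**PROPOSITION 3. Suppose that $N+2p\le2j$, and let $d$ be prime to $p$, with $d\le2n+1\le d+p-2$. Suppose that the map $CP^{2n+1}\to S^j$ induced by $f$ factors stably through $CP^{2n+1}/CP^{d-1}$, with value $t\in\pi^s_{2d-j}$ on the bottom cell.**

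**If $H(c)\,t\,\alpha_1$ is stably nonzero, then $F(c,f)$ is not topologically equivalent to a Hopf fibration.**

**Proof.**

The inclusion $O(4)\subset\mathrm{Homeo}(S^3)$ is a weak homotopy equivalence [Cerf 1968, Hatcher 1983]. So a topological equivalence with a Hopf fibration would identify the two 4-plane bundles, and one of $\mu_\pm$ would be null-homotopic. It cannot be $\mu_-$. We must show that $\mu_+=\hat c\circ f$ is essential on $M$.

We localize at $p$. All maps to $S^j$ below are in the stable range.

***Step 1: moving the hypothesis to the new base.***

Let $Y\to M$ be the unit sphere bundle of $\Lambda^-$. For the Hopf fibration it is $CP^{2n+1}\to HP^n$. By Proposition 1(b), the manifold $Y$ is homotopy equivalent to $CP^{2n+1}$.

Take a regular value of $f$ as the base point of $S^j$, and let $A\subset CP^{2n+1}$ be its preimage. By Proposition 1(c), the open set $O=CP^{2n+1}-A$ is also an open subset of $Y$, carrying the same map $f$. In both manifolds its complement has codimension $j$.

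The space $CP^{2n+1}/CP^{d-1}$ is the Thom space $\Theta$ of the normal bundle of a linear subspace $Q=CP^{2n+1-d}$. Since $\dim Q<j-1$, we may isotope $Q$ into $O$. By hypothesis, $f$ is homotopic on $CP^{2n+1}$ to the collapse onto a thin tube about $Q$, followed by a map $\Theta\to S^j$ with value $t$ on the bottom cell.

Since $\dim A=N-2-j<j-1$, this homotopy can be taken relative to $A$. It is then a homotopy on the one-point compactification of $O$, and so is valid on $Y$ as well.

The class of $Q$ generates the homology of $O$, and hence of $Y$, in its degree. By Poincaré duality, the collapse $Y\to\Theta$ is an isomorphism on $H^{2d}$. Precomposing $f$ with a homotopy equivalence $CP^{2n+1}\to Y$, we get a map $f'$ which factors through $CP^{2n+1}/CP^{d-1}$, with value $\pm t$ on the bottom cell.

***Step 2: the map $\hat c\circ f'$ is essential.***

By Tool 1, the space $CP^{d+p-2}/CP^{d-1}$ is a wedge of spheres. So $f'$ extends over $CP^{d+p-2}$.

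Let $\eta:S^{2d+q-1}\to CP^{d+p-2}$ be the Hopf map. Its components on all but the bottom sphere of the wedge vanish, again by Tool 1. Its component on the bottom sphere is a nonzero multiple of $\alpha_1$, because $\mathcal Px^d=d\,x^{d+p-1}\ne0$ in $H^*(CP^\infty;F_p)$. Thus $f'\eta$ is a unit times $t\alpha_1$.

This class is a double suspension. By Tool 2(b), the element of $\pi_*(S^3)$ corresponding to $\hat c\circ f'\circ\eta$ has stable Hopf invariant equal to a unit times $H(c)\,t\,\alpha_1$. So it is nonzero.

If $\hat c\circ f'$ were null on $CP^{2n+1}$, then its extension would factor through $CP^{d+p-2}/CP^{2n+1}$. But $\eta$ is null in that space, which is a contradiction. ∎

# INVARIANT MAPS BETWEEN SPHERES

## Maps invariant under a circle.

**LEMMA 2. Let $m\ge pq$ be a multiple of $p$. Then there is a map $S^{2m-1}\to S^{2m-1-\ell}$, invariant under the scalar action of the circle, whose stable class is a unit times $\beta_1$.**

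**Proof.**

We are in the stable range. So it suffices to produce a $p$-local stable map on $CP^{m-1}$ and then clear denominators.

Let $i=m-(p-1)^2$. Define a map $CP^{m-1}/CP^{i-1}\to S^{2m-1-\ell}$ by putting $\alpha_1$ on the bottom cell $S^{2i}$. The obstructions to extending it over the other cells lie in even stems strictly between $0$ and $\ell$, and so they vanish.

Its composite with the Hopf map lies in $\pi_\ell^s$. If this composite were zero, the map would extend over $CP^m/CP^{i-1}$. In the mapping cone of the extension, $\mathcal P$ takes the bottom class to a unit times the suspension of $x^i$. Since $i\equiv-1\pmod p$,

$$\mathcal P^{p-1}x^i=(-1)(-2)\cdots(-(p-1))\,x^m\ne0,$$

where exponents on $\mathcal P$ denote iteration. This contradicts the Adem relation $\mathcal P^p=0$. So the composite generates $\pi^s_\ell$. ∎

## From the torus to the whole group.

**PROPOSITION 4. Let $f_0:S(V)\to S^j$ be $T$-invariant, with $N<2j$. Then there is a smooth $G$-invariant map $f:S(V)\to S^j$ whose stable class on $S(V)/T$ is a unit times $\sum_{w\in W}f_0\circ w$.**

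**In particular, as a map of spheres, $f$ is stably a unit times $f_0$.**

**Proof.**

Write $S=S(V)$, let $N_T$ be the normalizer of $T$, and let $\pi^*_s$ denote $p$-local stable cohomotopy. All the orbit spaces below are finite complexes.

For a finite $W$-complex $X$, we have $\pi_s^*(X/W)=\pi_s^*(X)^W$. Indeed, both sides are cohomology theories because $|W|$ is invertible, and they agree on orbits. So the sum in the statement comes from $S/N_T$.

The cohomology of $G/T$ lies in even degrees and has total rank $|W|$. Hence $G/N_T$ has its $F_p$-cohomology in even degrees and has Euler characteristic 1. It is therefore $F_p$-acyclic.

The fibres of $S/N_T\to S/G$ are the orbit spaces of the isotropy groups $G_x$ acting on $G/N_T$. They are $F_p$-acyclic by Tool 4. By the Vietoris–Begle theorem, this map is an isomorphism on $F_p$-cohomology, and hence on $\pi_s^*$.

So the sum comes from $S/G$. After multiplication by an integer prime to $p$, it is represented by an actual map $S/G\to S^j$, since we are in the stable range. To make the resulting invariant map smooth, approximate it by a smooth map to $R^{j+1}$, average over $G$, and normalize.

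Finally, $G$ is connected, so each $f_0\circ w$ is homotopic to $f_0$ on $S$. ∎

# COUNTEREXAMPLES

## Elements of $\pi_*(S^3)$.

By Tool 2(a), $\beta_1$ desuspends to a map $S^{2p-1+\ell}\to S^{2p-1}$. Note that $2p-1+\ell=2(p^2-1)-1$, and that for $s<p$ the stem of $\beta_s$ is at most $(p^2-2)q-2$. So each $\beta_s$ desuspends to a class of order $p$ on $S^{2p-1+\ell}$.

Composing these classes and their suspensions gives, for $r\ge1$ and $1\le s<p$, an element

$$z_{r,s}\in\pi_*(S^{2p-1}),\qquad pz_{r,s}=0,\qquad\text{with stable class }\beta_1^r\beta_s .$$

## Mapping cones of the wrong homotopy type.

We prove Theorem A. Take $G=U(4)$ and $m=p(p^2+3)/4$. Then $N=8m=2p(p^2+3)$, and $p$ divides both $m$ and $n+1$. Since $p\ge11$, we have $m\ge pq$.

Apply Lemma 2 to each of the four rows, and take the join of the resulting maps. This gives a $T$-invariant map

$$f_0:S^{N-1}\to S^j,\qquad j=N-1-4\ell,$$

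whose stable class is a unit times $\beta_1^4$. We have $N<2j$, because $N\ge8pq>8\ell+2$. By Proposition 4, there is a smooth $G$-invariant map $f$ whose stable class is also a unit times $\beta_1^4$.

Let $c=\alpha\circ\Sigma z_{p-8,5}$. Its stem is

$$(q-1)+(p-3)\ell+8p=N-5-4\ell=j-4,$$

so $c\in\pi_{j-1}(S^3)$.

For $a=0,1,\dots,(p-1)/2$, consider the fibration $F(ac,f)$, taking the Hopf fibration when $a=0$. Up to a unit independent of $a$, its class $v$ stabilizes to

$$a\,\alpha_1\beta_1^{p-4}\beta_5 .$$

By Tool 1, these classes are distinct modulo $p$ and up to sign. By Proposition 2, no two of the mapping cones are homotopy equivalent. The one with $a=0$ is $HP^{n+1}$. Fibre homotopy equivalent fibrations have homotopy equivalent mapping cones, so this proves Theorem A. ∎

## Counterexamples in all large dimensions.

We prove Theorem B. The plan is to build an invariant map on a slightly larger sphere, where Lemma 2 applies, and then restrict it.

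***Choosing the prime.***

Let $\nu=n+1$ be large. We claim that there is a prime $p$ with

$$\nu/p^3\in[0.40,\,0.41],\qquad \{\nu/p^2\}\in[0.15,\,0.20],\qquad\{\nu/p\}\in[0.8,\,0.9],$$

where braces denote the fractional part.

The first condition defines an interval $I\subset[P,2P]$, with $P$ and the length of $I$ both comparable to $\nu^{1/3}$. Apply Tool 5 to a nonnegative bump function $\psi$ supported in the rectangle given by the other two conditions. As $t$ crosses $I$, the function $\nu/t^2$ runs through a number of periods comparable to $P$. During each of them, $\nu/t$ does the same at nearly constant speed. So the integral is at least a constant times $P/\log P$, which exceeds the error term. This proves the claim.

Put $b=2\lceil\nu/p\rceil$, and divide with remainder:

$$b=k(p-1)+s,\qquad0\le s<p-1 .$$

Then $b/(2p-2)=\nu/p^2+\nu/p^3+O(1/p)$. For large $\nu$, our three conditions give:

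- $k$ is odd, and $0.79p\le k\le0.83p$;
- $0.09p\le s\le0.23p$;
- $pb-2\nu$ is even, and lies between $0.2p$ and $0.4p$.

Define

$$r=k-s,\qquad d=pb-(k-1),\qquad j=2d-9\ell .$$

Then $10\le r\le p-3$, the integer $d$ is prime to $p$, and $d\le2n+1\le d+p-2$. Since $N$ has order $p^3$ and $\ell$ has order $p^2$, we also have $N+2p\le2j$ and $2pb<2j$.

***Choosing the representation.***

Let $G=U(4)\times U(6)$. As $b$ is even and has order $p^2$, we can choose multiples $m,m'\ge pq$ of $p$ with $4m+6m'=pb$. Let $V^+$ be the corresponding representation, of complex dimension $pb$.

The even number $pb-2\nu$ is a sum of fours and sixes. Deleting columns of these lengths leaves a subrepresentation $V\subset V^+$ of real dimension $N$.

***A map invariant under the torus.***

On the first nine rows of $V^+$, use the maps of Lemma 2. On the last row $C^{m'}$, put $a=m'-(k-1)$ and use a map

$$S^{2m'-1}\to CP^{m'-1}/CP^{a-1}\to S^{2a}$$

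whose second factor has degree prime to $p$ on the bottom cell. This exists because, for $k<p$, the middle space is $p$-locally a wedge of spheres. The join of these ten maps is a $T$-invariant map $f_0:S(V^+)\to S^j$.

Let $V'$ be the sum of the first nine rows and the subspace $C^a$ of the last. It has complex dimension $d$. The map $f_0$ sends $S(V')$ into a cone in $S^j$, namely the join of the first nine target spheres with the base point of the last. We collapse this cone.

Now let $J$ be any complex structure on $V^+$ which equals $\pm i$ on each row. On the projective space of $(V^+,J)$, the map $f_0$ factors through the quotient by $P(V')=CP^{d-1}$.

The bottom cell of this quotient is the chart in which the next coordinate equals 1, and so is a copy of $V'$. On this chart, up to radial reparametrization, $f_0$ is the product of the cone on the join of the first nine maps with our map on $C^a$. Its stable class $t$ is a unit times $\beta_1^9$. The map on the chart does not involve $J$, so $t$ depends on $J$ only through the complex orientation of $V'$.

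***Averaging.***

Let $J$ be the complex structure which generates the circle $K\cap T$. For $w\in W$, the map $f_0\circ w$ on the projective space of $J$ corresponds to $f_0$ on the projective space of $wJw^{-1}$.

All the structures $wJw^{-1}$ give the same orientation to $V^+$, since $G$ is connected. They also give the same orientation to the complement $C^{k-1}$ of $V'$, since $k-1$ is even. Hence they give the same orientation to $V'$.

Linear subspaces of equal dimension in projective space are isotopic. So every $f_0\circ w$ factors up to homotopy through $CP^{pb-1}/CP^{d-1}$, with the same value $t$ on the bottom cell.

Apply Proposition 4 to $V^+$, and restrict the result to $S(V)$. We obtain a smooth $G$-invariant map $f:S(V)\to S^j$. On $CP^{2n+1}$ it factors stably through $CP^{2n+1}/CP^{d-1}$, and its value on the bottom cell is a unit times $\beta_1^9$.

***The fibration.***

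By Tool 2(b), there is a $p$-primary class $c\in\pi_*(S^3)$ with $H(c)=\Sigma^2z_{r-9,s}$. Since $2d=k\ell+2ps+2$, its degree is

$$2p+1+(k-9)\ell+2p(s-1)=j-1 .$$

By Tool 1,

$$H(c)\,\beta_1^9\,\alpha_1=\alpha_1\beta_1^r\beta_s\neq0 .$$

By Proposition 3, the smooth great 3-sphere fibration $F(c,f)$ of $S^{4n+3}$ is not topologically equivalent to a Hopf fibration. This proves Theorem B. ∎

# REFERENCES

1962 Hirosi Toda, *Composition Methods in Homotopy Groups of Spheres,* Annals of Math. Studies 49.

1968 Jean Cerf, *Sur les difféomorphismes de la sphère de dimension trois,* Lecture Notes in Math. 53.

1971, 1972 Shichirô Oka, *The stable homotopy groups of spheres I, II,* Hiroshima Math. J. 1 and 2.

1973 S. Feder and S. Gitler, *Mappings of quaternionic projective spaces,* Bol. Soc. Mat. Mexicana 18.

1974 Victor Snaith, *A stable decomposition of $\Omega^nS^nX$,* J. London Math. Soc. 7, 577-583.

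1976 F. R. Cohen, T. J. Lada and J. P. May, *The Homology of Iterated Loop Spaces,* Lecture Notes in Math. 533.

1976 Robert Oliver, *A proof of the Conner conjecture,* Annals of Math. 103, 637-644.

1978 Karlheinz Knapp, *Rank and Adams filtration of a Lie group,* Topology 17, 41-52.

1983 Herman Gluck and Frank Warner, *Great circle fibrations of the three-sphere,* Duke Math. J. 50, 107-132.

1983 Herman Gluck, Frank Warner and C. T. Yang, *Division algebras, fibrations of spheres by great spheres and the topological determination of space by the gross behavior of its geodesics,* Duke Math. J. 50, 1041-1076.

1983 Allen Hatcher, *A proof of the Smale conjecture,* Annals of Math. 117, 553-607.

1986 Douglas Ravenel, *Complex Cobordism and Stable Homotopy Groups of Spheres,* Academic Press.

1986 Hajime Sato, *On topological Blaschke conjecture III,* in Lecture Notes in Math. 1201.

1990 C. T. Yang, *Smooth great circle fibrations and an application to the topological Blaschke conjecture,* Trans. Amer. Math. Soc. 320.

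2004 Benjamin McKay, *The Blaschke conjecture and great circle fibrations of spheres,* Amer. J. Math. 126, 1155-1191; corrected in arXiv:math/0112027.

2015 Benjamin McKay, *Summary of progress on the Blaschke conjecture,* ICCM Not. 3, No. 2, 33-45; revised in arXiv:1309.1326.

2018 Patricia Cahn, Herman Gluck and Haggai Nuchi, *Germs of fibrations of spheres by great circles always extend to the whole sphere,* Algebr. Geom. Topol. 18, 1323-1360; arXiv:1502.03428.

2019 Herman Gluck and Jingye Yang, *Great circle fibrations and contact structures on odd-dimensional spheres,* arXiv:1901.06370.

2022 Michael Harrison, *Skew and sphere fibrations,* arXiv:2203.16412.

2022 K. Matomäki, M. Radziwiłł, X. Shao, T. Tao and J. Teräväinen, *Singmaster's conjecture in the interior of Pascal's triangle,* Quart. J. Math. 73, 1137-1177.

2026 OpenAI, *The metric Blaschke theorem,* preprint, github.com/openai/math.
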